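\documentclass{amsart}
\usepackage{amssymb,mathtools,stmaryrd}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Dip}{\mathsf{Dip}}
\newcommand{\Almost}{\mathsf{Almost}}
\newcommand{\Repair}{\mathsf{Repair}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Straight}{\mathsf{Straight}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\DeclarePairedDelimiter\ii{\llbracket}{\rrbracket}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conjecture*}{Super-roughness Conjecture}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Super-roughness of the Oslo ricepile}
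\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Oslo ricepile is a one-dimensional model of self-organized criticality. Its odometer is a discrete quenched Edwards--Wilkinson interface at the depinning threshold. Simulations have indicated for three decades that this interface is \emph{super-rough}, with a roughness exponent near $5/4$, while the classical Harris argument reaches only the value $1$. We prove that the exponent is strictly larger than $1$. In the steady state of a pile of length $L$, the heights fluctuate on average by at least $L^c$ for some $c>0$. The proof builds on an idea that Hoffman, Johnson, and Junge introduced for activated random walk, which is to treat all stable odometers at once as the paths of an oriented percolation process.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A pile that is fed slowly builds itself up to a critical slope and then sheds its surplus in avalanches of all sizes. This is the picture of \emph{self-organized criticality} put forward by Bak, Tang, and Wiesenfeld \cite{BTW}. Their automaton does not display it in one dimension, where it settles into a single rigid ramp. Real piles can behave differently. Frette et al.\ found broadly distributed avalanches in a pile of long-grained rice held between two plates \cite{Frette}, and Christensen et al.\ proposed a minimal stochastic model for the experiment \cite{Oslo}. Now called the \emph{Oslo model}, it has become a standard testing ground for the theory.

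In the Oslo model, each site $x\in\{1,\dots,L\}$ carries a stack of $h_x$ grains, and $h_{L+1}=0$. Each site also has a threshold, equal to $2$ with probability $p\in(0,1)$ and to $1$ otherwise. When the slope $h_x-h_{x+1}$ exceeds its threshold, site $x$ \emph{topples}: one grain moves from $x$ to $x+1$, or leaves the system if $x=L$, and the threshold at $x$ is resampled. Grains are added one at a time at site~$1$, and after each addition the pile topples until it is stable. The resulting Markov chain has a unique steady state \cite{Dhar}.

\subsection{The roughness exponent}

The \emph{odometer} of the pile records how often each site has toppled. It evolves as a discrete elastic line dragged through a random medium, that is, as a quenched Edwards--Wilkinson interface at its depinning threshold \cite{PB,Pruessner}. The odometer is expected to fluctuate on the scale $L^\zeta$, where $\zeta$ is the \emph{roughness exponent}. The heights are the gradient of the odometer, and so they should fluctuate on the scale $L^{\zeta-1}$. The usual scaling relations express the avalanche exponents of the pile in terms of $\zeta$.

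The value $\zeta=1$ is a natural barrier. A line that explores a window of height $L^\zeta$ meets $L^{1+\zeta}$ random thresholds. Their empirical mean fluctuates by $L^{-(1+\zeta)/2}$, and a force of this size displaces the line by $L^{(3-\zeta)/2}$. This heuristic, a version of the Harris criterion \cite{CCFS}, gives $\zeta\geq1$. The one-loop renormalization group also gives $\zeta=1$ \cite{NSTL}, and Narayan and Fisher argued that the one-loop formula holds to all orders \cite{NF}. Simulations disagreed from the start \cite{Leschhorn}, which led to the following prediction.

\begin{conjecture*}
In one dimension, $\zeta>1$. The line fluctuates by more than its length, and the fluctuations of the heights of the pile grow as a power of $L$.
\end{conjecture*}

\subsection{Main results}

We prove the conjecture for the Oslo model. Expectations below refer to the steady state.

\begin{thm}\label{thm:heights}
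For each $p\in(0,1)$ there is $c>0$ such that for all large $L$,
\[
  \frac1L\sum_{x=1}^L\E\abs[\big]{h_x-\E h_x}\geq L^c .
\]
\end{thm}

In particular, the average of $\operatorname{Var}h_x$ over the pile is at least $L^{2c}$. Our second result concerns the line itself. Let $u_L(x)$ be the number of topplings at $x$ minus the number of grains added. Up to a deterministic function of $x$, it equals $-(h_1+\dots+h_x)$. Set
\[
  \omega(L)=\E\max_{1\leq x\leq L}\abs[\big]{u_L(x)-\E u_L(x)}.
\]

\begin{thm}\label{thm:line}
For each $p\in(0,1)$ there is $c>0$ such that for all large $L$, some $k\leq L$ satisfies $\omega(k)\geq L^ck$. In particular,
\[
  \limsup_{L\to\infty}\frac{\log\omega(L)}{\log L}\geq1+c.
\]
\end{thm}

Our constant $c$ is tiny. We do not prove that the exponent exists as a limit, or that it equals its conjectured value $5/4$.

\subsection{Prior results}

What is known about $\zeta$ comes from physics. Chauve, Le Doussal, and Wiese found a positive two-loop correction to the formula of Narayan and Fisher \cite{CLW}. Simulations give $\zeta\approx1.250$ \cite{FBK}. Grassberger, Dhar, and Mohanty conjectured from large simulations of the Oslo model that $\zeta=5/4$ exactly \cite{GDM}, and Shapira and Wiese gave a heuristic argument for this value \cite{SW}. Dhar determined the steady state and the relaxation spectrum of the Oslo model \cite{Dhar}, but his description has not led to asymptotics for the fluctuations.

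Rigorous work on interfaces in random media has mostly addressed whether they are pinned or move ballistically \cite{DDS,BT,DS,FI}. We know of no earlier proof that a one-dimensional interface at depinning is super-rough.

There has been more progress on activated random walk, which is believed to share the exponents of the Oslo model. Hoffman, Johnson, and Junge proved the density conjecture in one dimension by encoding the stable odometers in a process they call \emph{layer percolation} \cite{HJJ}, and Forien gave a second proof \cite{Forien}. Further critical features of the stationary state are established in \cite{HJJM,JJM}. The second of these papers conjectures that one exponent governs density fluctuations, avalanches, and remixing. Our theorems show that the analogous exponent of the Oslo model, $\zeta-1$, is positive. They do not cover activated random walk, because we use Harris's inequality \cite{Harris} and that model is not monotone in its jump instructions.

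\subsection{Proof sketch}

\subsubsection*{Stable odometers as paths}
Following \cite{HJJ}, we set the dynamics aside and study the set of all stable odometers. These are the paths of an oriented percolation process on pairs (value, slope). We borrow three more ideas from \cite{HJJ}. The process is invariant under shears, paths that cross can be spliced, and all paths can be controlled simultaneously by a union bound over coarse \emph{signatures}. The splicing is also the mechanism by which local supersolutions are combined in \cite{DDS}.

\subsubsection*{Bends}
After subtracting a parabola, we measure roughness at scale $m$ by the largest convex bend $Z_m$ that a path can make over $2m$ sites. The goal is to show that the size of $Z_m$ cannot stay near one value $g$ over a long range of scales. Supposing that it does, we first show that convex bends of order $g$ occur with positive probability. They can be concatenated, so bends of size $Mg$ occur as well, for any fixed $M$.

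\subsubsection*{Good starting points are rare}
Call a location good if a very long path leaves it without losing much slope. If good locations were common, then some bend of size $Mg$ would have a good location on each side. Splicing would then produce a bend of order $Mg$ at a much larger scale, contrary to our supposition. So good locations are rare.

\subsubsection*{Beating the Harris bound}
On the other hand, at a typical site the true odometer passes through a location that is good either to the left or to the right. Goodness is decided by the randomness on one side only. So the randomness that moves the odometer lies in a sparse and predictable set. Repeating the Harris argument on this set gives fluctuations much larger than $g$, a contradiction. This step combines a local modification in the style of Aizenman and Grimmett \cite{AG} with the orthogonality argument of O'Donnell and Servedio \cite{OS}. It has a precedent in the strict inequalities for planar percolation exponents \cite{KZ}.

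\section{Odometers}

\subsection{The sitewise construction}

Let $\xi(x,r)$, for $(x,r)\in\ZZ^2$, be independent Bernoulli$(p)$ random variables. After site $x$ has toppled $r$ times, we take its threshold to be $1+\xi(x,r)$. Write $\ii{a,b}=\{a,\dots,b\}$ and $\Delta u(x)=u(x+1)-2u(x)+u(x-1)$.

Start with all slopes equal to $1$ and add $t$ grains. Let $u(x)$ be the number of topplings at $x\in\ii{1,L}$, and put $u(0)=t$ and $u(L+1)=u(L)$. Then
\begin{equation}\label{eq:heights}
  h_x=L+1-x+u(x-1)-u(x),
\end{equation}
and the slope at $x$ is $1+\Delta u(x)$. This suggests the following definition.

\begin{define}
A \emph{path} (or stable odometer) on $\ii{a,b}$ is a function $u\colon\ii{a,b}\to\ZZ$ such that $\Delta u(x)\leq\xi(x,u(x))$ for all $a<x<b$.
\end{define}

\begin{lemma}[Least-action principle]\label{lem:lap}
If $t\geq L^2$, then the odometer is the smallest path on $\ii{0,L+1}$ with $u(0)=t$ and $u(L+1)=u(L)$.
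\end{lemma}
\begin{proof}
Let $v$ be any such path. Since $\Delta v\leq1$, we have $v(x-1)-v(x)\leq L+1-x$, and hence $v\geq0$. Suppose that some toppling is the first to take the count at a site $x$ above $v(x)$. Just before it, the count at $x$ equals $v(x)$ and the other counts are at most those of $v$. The slope at $x$ is then at most $1+\Delta v(x)\leq1+\xi(x,v(x))$, so the toppling cannot occur. The constant function $t$ is one choice of $v$, so the toppling terminates, and the final counts form a path with the required boundary values.
\end{proof}

By translation invariance of $\xi$, the joint law of $u-t$ and the current thresholds is the same for all $t\geq L^2$. It is therefore the steady state, and $u_L=u-t$.

\subsection{Layer percolation}\label{sec:paths}

Say that the cell $(r,s)$ at site $x$ \emph{infects} the cells $(r+s',s')$ at site $x+1$ for all integers $s'\leq s+\xi(x,r)$. A function $u$ is a path exactly when its cells $(u(x),u(x)-u(x-1))$ infect one another in turn. This is the counterpart for the Oslo model of the layer percolation of \cite{HJJ}. The law of the set of paths is invariant under translation and reflection of the sites, and under adding an affine function with integer coefficients. Raising $\xi$ can only create paths.

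\begin{lemma}[Splicing]\label{lem:splice}
Let $u_j$ be finitely many paths on intervals $I_j$ whose union is an interval $I$. Suppose that whenever an interior point $x$ of $I$ is an endpoint of $I_j$, there is $k$ such that $x$ is interior to $I_k$ and $u_k(x)\leq u_j(x)$. Then $u=\min_ju_j$, taken at each site over the paths defined there, is a path on $I$.
\end{lemma}
\begin{proof}
At an interior point $x$, the minimum is attained by some $u_k$ with $x$ interior to $I_k$. Thus $\Delta u(x)\leq\Delta u_k(x)\leq\xi(x,u(x))$.
\end{proof}

The paths on $\ii{a,b}$ whose end values are at least two given integers form a nonempty family. It is bounded below and closed under minima, so it has a smallest element. This element takes the given end values, since lowering an end value of a path leaves it a path. We call it a \emph{least path}. Splicing gives the following property:
\begin{equation}\label{eq:minimal}
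\parbox{0.8\textwidth}{If $u$ is a least path, $v$ is a path on a subinterval $J$, and $v\geq u$ at the endpoints of $J$, then $v\geq u$ on $J$.}
\end{equation}
In particular, restrictions of least paths are least paths. The odometer in Lemma~\ref{lem:lap} is a least path on $\ii{0,L}$. Indeed, its minimum with any path that has the same end values, extended by $u(L)$ at $L+1$, satisfies the conditions of that lemma.

A least path on an interval of length $2m$ lies at most $m^2/2$ below its chord, because $\Delta u\leq1$. It lies at most $m+1$ above its chord, because affine functions with integer coefficients are paths.

\subsection{Bends}

Fix $\rho\in[0,1]$, to be chosen in Section~\ref{sec:pile}. Until then we subtract $\rho x^2/2$ from every path and denote the results by capital letters, as in $U(x)=u(x)-\rho x^2/2$. We still call them paths. The only effect on the symmetries above is that a translation now also adds a deterministic affine function.

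\begin{define}
A \emph{triple} consists of points $(t_1,y_1),(t_2,y_2),(t_3,y_3)$ with integers $t_1<t_2<t_3$ and real $y_i$. Its \emph{legs} are $t_2-t_1$ and $t_3-t_2$, and it is an \emph{$m$-triple} if both equal $m$. Its \emph{bend} is
\[
  \frac{y_3-y_2}{t_3-t_2}-\frac{y_2-y_1}{t_2-t_1}.
\]
The triple is \emph{open} if some path $U$ on $\ii{t_1,t_3}$ satisfies $U(t_1)\geq y_1$, $U(t_2)\leq y_2$, and $U(t_3)\geq y_3$. It is \emph{$H$-open} if this path can be chosen within distance $H$ of the line through the first and third points.
\end{define}

Both events are increasing in $\xi$ and depend only on sites strictly between $t_1$ and $t_3$. Being $H$-open depends only on the variables in the corresponding tube. If a triple is open, then the least path whose end values are the smallest possible ones at or above $y_1$ and $y_3$ is a witness. By the bounds at the end of Section~\ref{sec:paths},
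\begin{equation}\label{eq:crude}
  \text{every open $m$-triple is $4m^2$-open.}
\end{equation}

\begin{lemma}\label{lem:round}
Let $T$ and $T'$ have the same legs, in either order. If the bend of $T'$ is at most the bend of $T$ minus $3$, then $\P[T'\text{ is open}]\geq\P[T\text{ is open}]$.
\end{lemma}
\begin{proof}
After a reflection and a translation, the triples use the same sites. Let $d_i=y_i'-y_i$. The slope $\sigma_1$ of $(t_i,d_i)$ on the first leg exceeds its slope $\sigma_2$ on the second by at least $3$. Let $\lambda$ be the affine function with $\lambda(t_2)=\floor{d_2}$ and with an integer slope in $[\sigma_2+1,\sigma_1-1]$. Then $\lambda(t_1)\geq d_1$, $\lambda(t_2)\leq d_2$, and $\lambda(t_3)\geq d_3$. So adding $\lambda$ turns a witness for $T$ into a witness for $T'$.
\end{proof}

The \emph{$m$-bend} of a function $U$ at $t$ is $(U(t+m)-2U(t)+U(t-m))/m$. If $a_i$ is the $m$-bend at $im$, then
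\begin{equation}\label{eq:tent}
  \text{the $Km$-bend at $0$ equals }\sum_{\abs{i}<K}\Bigl(1-\frac{\abs i}{K}\Bigr)a_i .
\end{equation}

Let $Z_m$ be the $m$-bend at $0$ of $U$, where $u$ is the least path on $\ii{-m,m}$ with $u(\pm m)=0$. Since $-m^2/2\leq u(0)\leq0$, we have $\abs{Z_m}\leq m$. The event $\{Z_m\geq s\}$ says that a certain $m$-triple with bend $s$ is open. So for every $m$-triple $T$ with bend $s$,
\begin{equation}\label{eq:compare}
  \P[Z_m\geq s+3]\leq\P[T\text{ is open}]\leq\P[Z_m\geq s-3].
\end{equation}

\begin{lemma}\label{lem:chain}
If every $\ell$-triple with bend $s$ is open with probability at least $\delta$, then every $M\ell$-triple with bend $Ms$ is open with probability at least $\delta^{2M}$.
\end{lemma}
\begin{proof}
Sample the parabola through the three given points at spacing $\ell$. This gives $2M-1$ consecutive $\ell$-triples, each with bend $s$. By Harris's inequality, they are all open with probability at least $\delta^{2M}$. Their witnesses can then be spliced.
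\end{proof}

From now on a \emph{scale} is one of the numbers $1,2,4,\dots$. We measure the roughness at scale $m$ by
\[
  N(m)=\sup_{s>0}\,s\,\P\bigl[\abs{Z_m}\geq s\bigr]^{1/16}.
\]
Thus $N(m)\leq m$, and $N(m)\leq g$ means that $\P[\abs{Z_m}\geq bg]\leq b^{-16}$ for all $b>0$. Unless we say otherwise, $C$ and $c$ denote absolute positive constants that may change from line to line.

\section{Regularity of least paths}

Throughout this section $g\geq3$.

\begin{lemma}\label{lem:bins}
Suppose that $N(m)\leq g$. Fix a site $t$ and two intervals of length $gm$. The probability that some least path on $\ii{t-m,t+m}$ with end values in these intervals has an $m$-bend of absolute value at least $bg$ is at most $Cb^{-16}$.
\end{lemma}
\begin{proof}
Let $y_\pm$ be the lower endpoints of the intervals, let $\bar y$ be their average, and assume that $b>4$. If the bend is at least $bg$, then the triple with values $(y_-,\,\bar y+gm-bgm/2,\,y_+)$ is open. Its bend is $(b-2)g$. If the bend is at most $-bg$, then by \eqref{eq:minimal} the triple with values $(y_-+gm,\,\bar y+(b-1)gm/2,\,y_++gm)$ is not open. Its bend is $-(b-3)g$. By \eqref{eq:compare}, each of these events has probability at most $(b-4)^{-16}$.
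\end{proof}

\begin{lemma}[Confinement]\label{lem:confine}
Let $m$ be a scale, and suppose that $N(k)\leq g$ for all scales $k\leq m$. Fix a site $t$, an affine function $\lambda$, and $A\geq1$. With probability at least $1-CA^{-14}$, every least path on $\ii{t-m,t+m}$ with end values within $Agm$ of $\lambda$ stays within $3Agm$ of $\lambda$. Consequently, every $m$-triple $T$ satisfies
\begin{equation}\label{eq:confined}
  \P[T\text{ is $3Agm$-open}]\geq\P[T\text{ is open}]-CA^{-14}.
\end{equation}
\end{lemma}
\begin{proof}
For each $i\geq0$ with $m_i=2^{-i}m\geq1$, divide the interval into $2^i$ pieces of length $2m_i$. At each endpoint, cover the values within $3Agm$ of $\lambda$ by at most $7A2^i$ intervals of length $gm_i$. Apply Lemma~\ref{lem:bins} with $b=A2^{i/2}$ to every piece and every pair of intervals. The total failure probability is at most
\[
  C\sum_{i\geq0}2^i(A2^i)^2(A2^{i/2})^{-16}\leq CA^{-14}.
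\]
If nothing fails, then by induction on $i$, the path is within $\frac12Agm2^{-i/2}$ of its chord at the midpoint of each piece of level $i$. These errors sum to less than $2Agm$.
\end{proof}

The next lemma is a union bound over signatures, in the manner of \cite[Section~7]{HJJ}.

\begin{lemma}\label{lem:signature}
Suppose that $N(m)\leq g$, and let $U$ be the least path on $\ii{-Km,Km}$ with given deterministic end values. For $A\geq2$, the expected number of integers $\abs i<K$ such that the $m$-bend of $U$ at $im$ exceeds $Ag$ in absolute value is at most $CK/\log A$.
\end{lemma}
\begin{proof}
Let $k_i=\floor{U(im)/gm}$ and $b_i=k_{i+1}-2k_i+k_{i-1}$. The $m$-bend at $im$ is within $2g$ of $b_ig$. Since $k_{\pm K}$ are deterministic, the sequence $(b_i)$ determines $(k_i)$.

Fix a possible value of the sequence $(b_i)$. If it occurs, then for each $i$ some least path on $\ii{(i-1)m,(i+1)m}$ has end values in two prescribed intervals of length $gm$ and has a bend of absolute value at least $(\abs{b_i}-2)g$. By Lemma~\ref{lem:bins}, this has probability at most $C(1+\abs{b_i})^{-16}$. These events are independent for even $i$, and also for odd $i$. Taking the geometric mean of the two resulting bounds, the sequence occurs with probability at most $\prod_iC(1+\abs{b_i})^{-8}$.

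Summing over sequences gives $\E\prod_i(1+\abs{b_i})\leq C^K$. By Jensen's inequality, $\E\sum_i\log(1+\abs{b_i})\leq CK$, and the lemma follows.
\end{proof}

\section{Inserting a bend}

A convex bend at a small scale may be very unlikely at any one location, but a large region offers many locations. If long paths can often be attached on both sides, then the bend becomes visible at the large scale.

\begin{lemma}[Insertion]\label{lem:insert}
Let $m$ and $n$ be scales, let $M\geq0$ be an integer with $(M+1)m\leq n/2$, and let $v>0$ and $H\geq1$. Suppose that
\begin{enumerate}
\item every $m$-triple with bend $v$ is $H$-open with probability at least $\beta>0$;
\item some triple with legs $m$ and $n-(M+1)m$ and with bend at least $s$ is open with probability $\pi$.
\end{enumerate}
If $S:=(M+\frac12)v+s-3\geq0$, then
\[
  \P\Bigl[Z_n\geq S-3-\frac{10H}{n\beta^{2M+1}}\Bigr]\geq\frac{\pi^4}{2}.
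\]
\end{lemma}
\begin{proof}
Let $y(x)=vx^2/2m$ for $\abs x\leq(M+1)m$, and set
\[
  y(\pm n)=y((M+1)m)+S\bigl(n-(M+1)m\bigr)\geq Sn/2.
\]
Let $B_0$ be the event that the $2M+1$ $m$-triples on the graph of $y$ centered at $-Mm,\dots,Mm$ are all $H$-open. By Harris's inequality, $\beta':=\P[B_0]\geq\beta^{2M+1}$. Let $R_0$ be the event that the triple on the graph of $y$ at the sites $Mm$, $(M+1)m$, $n$ is open, and let $L_0$ be its mirror image. This triple has bend $s-3$, so both events have probability at least $\pi$ by Lemma~\ref{lem:round}.

Define $B_j,R_j,L_j$ in the same way with $y$ lowered by $j\ceil{4H}$, for $0\leq j<J:=\ceil{1/\beta'}$. Hypothesis (1) forces $vm/2\leq H$. So at each site, the tubes on which $B_0$ depends lie in an interval of length $3H$. Hence the events $B_j$ are independent. Let $X=\sum_j\1\{L_j\cap B_j\cap R_j\}$. By Harris's inequality $\E X\geq J\pi^2\beta'$, while
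\[
  \E X^2\leq\E\Bigl(\sum_j\1_{B_j}\Bigr)^2\leq J\beta'+(J\beta')^2\leq2(J\beta')^2.
\]
Therefore $\P[X>0]\geq\pi^4/2$.

If $X>0$, then splicing the witnesses gives a path on $\ii{-n,n}$ that is at most $0$ at the origin and at least $Sn/2-5H/\beta'$ at both ends. So a fixed $n$-triple with bend $S-10H/(n\beta')$ is open, and \eqref{eq:compare} completes the proof.
\end{proof}

As a first consequence, a polynomially rare bend cannot be much larger than the typical roughness at larger scales.

\begin{lemma}\label{lem:steer}
Let $m$ and $n=2^km$ be scales with $k\geq1$, and let $D\geq3$. Suppose that $\P[\abs{Z_{m'}}\geq D]\leq1/(40k)$ for all scales $m\leq m'\leq n$. Suppose also that every $m$-triple with bend $v$ is $H$-open with probability at least $\beta$, where $1\leq H\leq\beta Dn$. Then $v\leq CDk$.
\end{lemma}
\begin{proof}
Let $y(0)=0$ and $y(2^im)=-iD2^im$. For $0\leq i<k$, the triple on the graph of $y$ at the sites $0$, $2^im$, $2^{i+1}m$ has bend $-2D$. By \eqref{eq:compare}, all $k$ of these triples are open with probability at least $39/40$. In that case splicing shows that the triple $(0,0),(m,0),(n,-kDn)$ is open. Its bend is at least $-2kD$.

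If $v>CDk$ with $C$ large, then Lemma~\ref{lem:insert} with $M=0$ gives $\P[Z_n\geq D]\geq\frac12(39/40)^4$. This contradicts the hypothesis.
\end{proof}

\section{Beating the Harris bound}

This section contains the main step. Once convex bends of order $g$ are likely, the roughness must exceed $g$ within a bounded number of further scales.

\begin{prop}\label{prop:main}
For all $\eta,\delta\in(0,1)$ there is $K_0=K_0(\eta,\delta)$ with the following property. If $\eta g\geq6$ and $\P[Z_\ell\geq\eta g]\geq\delta$ for a scale $\ell$, then $N(k)>g$ for some scale $k\leq K_0\ell$.
\end{prop}

\begin{proof}
We will choose constants in this order: absolute integers $A_0$ and $A$; then $M_0$, $\beta$, and $A_1$, which depend on $\eta$ and $\delta$; then $M$; and finally $K$. The numbers $M_0$ and $K$ are powers of two. Put $m=M_0\ell$ and $n=Km$, and suppose for a contradiction that $N(k)\leq g$ for all scales $k\leq n$.

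\subsubsection*{Step 1: Paths with one defect}
Let $U$ be the least path on $\ii{-n,n}$ with $U(\pm n)\in[0,1)$. Let $\Dip$ be the event that the triple $(-n,0),(0,-A_0gn),(n,0)$ is open. By \eqref{eq:compare} and Lemma~\ref{lem:confine}, we can fix $A_0$ so that
\[
  \P[\Dip]\leq\tfrac1{10}\qquad\text{and}\qquad\P\bigl[\max\abs U\leq A_0gn\bigr]\geq\tfrac9{10}.
\]
Let $\mathcal T$ be the set of multiples of $2m$ in $[-n/2,n/2]$. For $t\in\mathcal T$, let $\Almost(t)$ be the event that some function $V$ on $\ii{-n,n}$ has the following properties:
\begin{enumerate}
\item[(a)] $V$ is a path on $\ii{-n,t}$ and on $\ii{t,n}$;
\item[(b)] $V(\pm n)\geq0$, $V(0)\leq-A_0gn$, and $\max\abs V\leq Agn$;
\item[(c)] the $m$-bends of $V$ at $t-m$, $t$, and $t+m$ are at most $Ag$ in absolute value.
\end{enumerate}
Such a $V$ would be a witness for $\Dip$ were it not for a possible defect at $t$. We claim that if $A$ is large enough, then
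\begin{equation}\label{eq:almost}
  \sum_{t\in\mathcal T}\P[\Almost(t)\setminus\Dip]\geq K/3 .
\end{equation}

To prove this, take an even integer $h\in[10A_0g,10A_0g+2]$ and define
\[
  \tau_t(x)=\frac h2\bigl(\abs{x-t}-n\bigr)+\floor[\Big]{\frac{ht}{2n}}x+n .
\]
This function is integer-valued and is affine on each side of $t$, with $\Delta\tau_t(t)=h$. It satisfies $\tau_t(\pm n)\geq0$, $\tau_t(0)\leq-2A_0gn$, and $\abs{\tau_t}\leq hn$ on $\ii{-n,n}$. The array $\xi_t(x,r)=\xi(x,r-\tau_t(x))$ has the same law as $\xi$, and $V=U+\tau_t$ satisfies (a) for $\xi_t$.

Take $A\geq24A_0$. Then $V$ satisfies (b) whenever $\max\abs U\leq A_0gn$. It satisfies (c) whenever the three corresponding bends of $U$ are at most $Ag/2$ in absolute value. By Lemma~\ref{lem:signature}, we can fix $A$ so that the latter condition fails with probability at most $\frac1{10}$ on average over $t\in\mathcal T$. The average of $\P[\Almost(t)]$ is then at least $\frac8{10}$. Since $\abs{\mathcal T}\geq K/2$, this proves \eqref{eq:almost}.

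We now classify $V$ by its position and slope at $t$. Let
\[
  i=\floor[\Big]{\frac{V(t)}{gm}},\qquad j=\floor[\Big]{\frac{V(t+m)-V(t)}{gm}},\qquad\lambda(x)=igm+jg(x-t).
\]
Then $\abs i\leq AK$, and by (c),
\begin{equation}\label{eq:class}
  V(t)\geq\lambda(t)\qquad\text{and}\qquad\abs{V-\lambda}\leq4Agm\text{ at the sites }t\pm m,\ t\pm2m .
\end{equation}
Let $\Almost(t,i,j)$ be the event that $\Almost(t)$ has a witness in the class $(i,j)$.

\subsubsection*{Step 2: Repairing the defect}
Let $v=8Ag$. By \eqref{eq:compare}, every $\ell$-triple with bend $\eta g/2$ is open with probability at least $\delta$. Fix $M_0\geq16A/\eta$. By Lemma~\ref{lem:chain}, every $m$-triple with bend $v$ is open with probability at least $2\beta:=\delta^{2M_0}$. By \eqref{eq:confined}, we can fix $A_1$ so that every such triple is $H$-open with probability at least $\beta$, where $H=A_1gm$.

Let $\Repair(t,i,j)$ be the event that the triple
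\[
  \bigl(t-m,\,\lambda(t-m)+4Agm\bigr),\quad\bigl(t,\lambda(t)\bigr),\quad\bigl(t+m,\,\lambda(t+m)+4Agm\bigr)
\]
is $H$-open. Its bend is $v$. By \eqref{eq:class}, a witness for this event can be spliced with the two halves of a witness for $\Almost(t,i,j)$. Hence
\begin{equation}\label{eq:repair}
  \Almost(t,i,j)\cap\Repair(t,i,j)\subseteq\Dip .
\end{equation}

\subsubsection*{Step 3: A one-sided test}
Let $n_1=n/4-(M+1)m$, and take $K$ large enough that $n_1\geq n/8$. For $j\leq0$, let $\Test(t,i,j)$ be the event that the triple
\[
  \bigl(t+m,\,\lambda(t+m)-4Agm\bigr),\quad\bigl(t+2m,\,\lambda(t+2m)+4Agm\bigr),\quad\bigl(t+2m+n_1,\,-Agn\bigr)
\]
is open. For $j>0$, use instead the triple
\[
  \bigl(t-2m-n_1,\,-Agn\bigr),\quad\bigl(t-2m,\,\lambda(t-2m)+4Agm\bigr),\quad\bigl(t-m,\,\lambda(t-m)-4Agm\bigr).
\]
By (b) and \eqref{eq:class}, the function $V$ is itself a witness, so
\begin{equation}\label{eq:tested}
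  \Almost(t,i,j)\subseteq\Test(t,i,j).
\end{equation}

For $j\leq0$, the short leg has slope $(j+8A)g$. Since $\lambda(t+2m)\leq Agn$, the long leg has slope at least $-24Ag$. So the bend is at least $(\abs j-32A)g$, and the same holds for $j>0$ by symmetry. Apply Lemma~\ref{lem:insert} with top scale $n/4$. We take $M\geq5$ and then $K$ so large that $40H\leq gn\beta^{2M+1}$. The lemma gives
\[
  \tfrac12\P[\Test(t,i,j)]^4\leq\P\bigl[Z_{n/4}\geq(M+\abs j)g\bigr]\leq(M+\abs j)^{-16}.
\]
Therefore
\begin{equation}\label{eq:rare}
  \P[\Test(t,i,j)]\leq2(M+\abs j)^{-4}.
\end{equation}

\subsubsection*{Step 4: Orthogonality}
Define
\[
  Y_{t,i,j}=\1_{\Test(t,i,j)}\bigl(\1_{\Repair(t,i,j)}-\P[\Repair(t,i,j)]\bigr).
\]
The repair event is increasing and depends on finitely many variables, all at sites strictly between $t-m$ and $t+m$. By Harris's inequality and Strassen's theorem \cite{Strassen}, there is a coupling of $\xi$ with an array $\xi'\geq\xi$ that has the law of $\xi$ conditioned on the repair event and agrees with $\xi$ outside these variables. The test has the same outcome for $\xi$ and $\xi'$. The events $\Dip$ and $\Almost(t,i,j)$ are increasing. So \eqref{eq:repair} and \eqref{eq:tested} give
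\begin{equation}\label{eq:lower}
\begin{split}
  \E[\1_{\Dip}Y_{t,i,j}]&=\P[\Repair(t,i,j)]\;\P\bigl[\xi'\in\Dip,\ \xi\in\Test(t,i,j)\setminus\Dip\bigr]\\
  &\geq\beta\,\P[\Almost(t,i,j)\setminus\Dip].
\end{split}
\end{equation}

Now fix $j$, and restrict $i$ to one residue class modulo $\ceil{2A_1}+1$. The repair events for different pairs $(t,i)$ then depend on disjoint tubes, and we claim that the variables $Y_{t,i,j}$ are orthogonal. Suppose that $j>0$, so that all tests look to the left. If $(t,i)\neq(t',i')$ and $t\leq t'$, then $\Repair(t',i',j)$ is independent of the pair consisting of $Y_{t,i,j}$ and $\Test(t',i',j)$. Hence $\E[Y_{t,i,j}Y_{t',i',j}]=0$. For $j\leq0$, the same argument applies with $t\geq t'$.

There are at most $3AK^2$ pairs $(t,i)$. Using \eqref{eq:rare} and summing over the residue classes, we obtain
\[
  \Bigl\|\sum_{t,i}Y_{t,i,j}\Bigr\|_2\leq C_1K(M+\abs j)^{-2},
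\]
where $C_1$ depends only on $A$ and $A_1$. Together with \eqref{eq:almost} and \eqref{eq:lower}, this yields
\[
  \frac{\beta K}{3}\leq\sum_{j\in\ZZ}\E\Bigl[\1_{\Dip}\sum_{t,i}Y_{t,i,j}\Bigr]\leq\frac{3C_1K}{M}.
\]
Neither $\beta$ nor $C_1$ depends on $M$ or $K$. Choosing $M>9C_1/\beta$ gives a contradiction, and the proposition holds with $K_0=KM_0$.
\end{proof}

\section{Polynomial growth of the roughness}

Proposition~\ref{prop:main} needs convex bends that have probability bounded below. The size of $N(\ell)$ might instead be due to very rare bends, or to concave ones. We show that neither explanation suffices at a scale after which $N$ grows slowly.

\begin{lemma}\label{lem:gain}
There are absolute constants $R,\delta_0,a_0>0$ with the following property. Let $\ell$ be a scale with $g:=N(\ell)\geq6R^2$, and suppose that $N(k)\leq g\max(1,k/\ell)^{a_0}$ for all scales $k\leq\ell^{21}$. Then $\P[Z_m\geq g/R^2]\geq\delta_0$ for some scale $m\leq\ell$.
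\end{lemma}

\begin{proof}
We take $R$ to be a large power of two and then choose $a_0\leq1/100$ with $R^{a_0}\leq2$. Note that $\ell\geq g\geq R$. By the definition of $N(\ell)$, there is $A\in[\frac12,\ell]$ such that $\P[Z_\ell\geq Ag]$ or $\P[Z_\ell\leq-Ag]$ is at least $(2A)^{-16}$.

\subsubsection*{Case 1: $\P[Z_\ell\geq Ag]\geq(2A)^{-16}$}
It is enough to bound $A$ by an absolute constant, since then $m=\ell$ works. Suppose that $A$ is large. By \eqref{eq:compare} and \eqref{eq:confined}, every $\ell$-triple with bend $Ag-3$ is $H$-open with probability at least $\beta$, where
\[
  H=3A^2g\ell\qquad\text{and}\qquad\beta=\tfrac12(2A)^{-16}.
\]
Let $n=2^k\ell$ with $A^{19}\leq2^k<2A^{19}$, so that $n\leq\ell^{21}$. The roughness at all scales up to $n$ is at most $2A^{0.19}g$. Hence Lemma~\ref{lem:steer} applies with $D=A^{1/2}g$. It gives $Ag-3\leq CA^{1/2}g\log A$, which is false for large $A$.

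\subsubsection*{Case 2: $\P[Z_\ell\leq-Ag]\geq(2A)^{-16}$}
Let $m=\ell/R$, $n=R\ell$, and $\epsilon=R^{-1/2}$. We suppose that $\P[Z_m\geq g/R^2]\leq R^{-20}$ and derive a contradiction. The idea is that a long path with no convex bends has few concave ones, and so it is nearly straight.

The roughness at all scales up to $n$ is at most $2g$. Let $U$ be the least path on $\ii{-n,n}$ with $U(\pm n)\in[0,1)$, and let $a_i$ be its $m$-bend at $im$, for $\abs i<R^2$. We claim that for large $R$, the following all hold with probability at least $\frac12$:
\begin{enumerate}
\item[(a)] $\max\abs U\leq Cgn$;
\item[(b)] $a_i\leq10g/R^2$ for all $i$;
\item[(c)] on each interval $\ii{(i-1)m,(i+1)m}$, the path $U$ is within $CR^{1/2}gm$ of its chord.
\end{enumerate}
Lemma~\ref{lem:confine} gives (a) with probability at least $\frac34$. Suppose that (a) holds and (b) fails. Round the values of $U$ to multiples of $gm/R^2$, downward at $(i\pm1)m$ and upward at $im$. This shows that one of at most $CR^{14}$ deterministic $m$-triples with bend at least $6g/R^2$ is open, which has probability at most $CR^{-6}$. For (c), round the end values to multiples of $gm$ and apply Lemma~\ref{lem:confine}, with parameter $R^{1/2}$, to each of the resulting $CR^6$ chords. The failure probability is at most $CR^{-1}$. This proves the claim.

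Assume (a)--(c). By (a) and \eqref{eq:tent}, we have $\sum_i(1-\abs i/R^2)a_i\geq-Cg$. Together with (b), this gives
\begin{equation}\label{eq:variation}
  \sum_{\abs i\leq R^2/2}\abs{a_i}\leq Cg .
\end{equation}
Divide $\ii{-n/2,n/2}$ into $R/2$ blocks of length $2\ell$. On at least $R/4$ of them, the sum of $\abs{a_i}$ is at most $Cg/R$. By (c), on each such block $U$ is within $C\epsilon g\ell$ of its chord.

Define the signature of $U$ as the sequence $k_i=\floor{U(2i\ell)/\epsilon g\ell}$ for $\abs i\leq R/4$. By \eqref{eq:variation}, the absolute values of its second differences sum to at most $CR$. By (a), its first two terms are at most $CR/\epsilon$ in absolute value. So there are at most $C^R$ possible signatures, and each determines the chords to within $\epsilon g\ell$.

Let $\pi$ be the supremum, over all blocks and all affine functions, of the probability that some path on the block stays within $C\epsilon g\ell$ of the function. Different blocks are independent. A union bound over signatures and sets of blocks gives $\frac12\leq C^R\pi^{R/4}$. Hence $\pi$ is bounded below by a constant that does not depend on $R$.

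Every affine function is within $\ell\leq\epsilon g\ell$ of one with integer coefficients on $\ii{-\ell,\ell}$. By the symmetries of the set of paths, there are therefore absolute constants $c$ and $C_2$ such that for \emph{every} affine function, with probability at least $c$, some path on $\ii{-\ell,\ell}$ stays within $C_2\epsilon g\ell$ of it. Apply this to the constant functions $-\rho\ell^2/2+(3i+1)C_2\epsilon g\ell$ for $0\leq i<j$. Their tubes are disjoint, so the $j$ events are independent. Any one of them implies that $Z_\ell\geq-6jC_2\epsilon g$. Thus
\[
  \P[Z_\ell<-6jC_2\epsilon g]\leq(1-c)^j\qquad\text{for all }j\geq1.
\]
It follows that $\P[Z_\ell\leq-Ag]\leq(C\epsilon/A)^{16}$, which contradicts the assumption of Case~2 when $R$ is large.
\end{proof}

\begin{prop}\label{prop:growth}
Let $\kappa>0$. There are $c>0$ and $L_0$, depending only on $p$ and $\kappa$, such that if $\rho\leq1-\kappa$ and $L\geq L_0$, then $N(m)\geq L^c$ for some scale $m\leq L$.
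\end{prop}
\begin{proof}
Let $g_0=6R^2$, and let $\ell_0$ be the smallest scale with $\kappa\ell_0\geq g_0+3$. Define
\[
  K=\max\bigl(K_0(1/(2R^2),\delta_0),\ \ell_0K_0(1/2,p^{2\ell_0})\bigr),
\]
and choose $a\in(0,a_0]$ with $K^a\leq2$. Let $\ell$ maximize $\max(N(m),g_0)/m^a$ over scales $m\leq L$, and put $g=\max(N(\ell),g_0)$. Then
\[
  g\geq g_0\ell^a\qquad\text{and}\qquad N(k)\leq g(k/\ell)^a\text{ for all scales }k\leq L.
\]
If $\ell\geq L^{1/21}$, then $N(\ell)=g\geq L^{a/21}$ and we are done. Suppose instead that $\ell<L^{1/21}$. For large $L$, we then have $N(k)\leq2g$ for all scales $k\leq K\ell$.

If $g>g_0$, then $g=N(\ell)$, and Lemma~\ref{lem:gain} gives a scale $m\leq\ell$ with $\P[Z_m\geq g/R^2]\geq\delta_0$. This contradicts Proposition~\ref{prop:main}, applied with $2g$ in place of $g$.

If $g=g_0$, then $\ell=1$. The function $u(x)=x(x+1)/2$ is a path on $\ii{-\ell_0,\ell_0}$ with probability at least $p^{2\ell_0}$. After centering, its $\ell_0$-bend is $(1-\rho)\ell_0\geq g_0+3$. So $\P[Z_{\ell_0}\geq g_0]\geq p^{2\ell_0}$ by \eqref{eq:compare}, and again Proposition~\ref{prop:main} is contradicted.
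\end{proof}

\section{Back to the pile}\label{sec:pile}

It remains to choose $\rho$ and to turn the growth of $N$, which may reflect bias or rare events, into typical fluctuations. In this section paths and triples are not centered. We write $Z^\circ_m\in[0,m]$ for $Z_m$ with $\rho=0$, so that $Z_m=Z_m^\circ-\rho m$. Let $z_m$ be a median of $Z_m^\circ$.

\subsection{Straight scales}

\begin{lemma}\label{lem:kappa}
There is $\kappa=\kappa(p)>0$ such that $z_m\leq(1-\kappa)m$ for all large $m$.
\end{lemma}
\begin{proof}
Let $u$ be the least path defining $Z^\circ_m$. It is determined by the nonnegative integers $e_x=1-\Delta u(x)$ for $\abs x<m$. By \eqref{eq:tent}, if $Z_m^\circ\geq(1-\kappa)m$, then $\sum_x(m-\abs x)e_x\leq\kappa m^2$. For $\theta=1/(\sqrt\kappa\,m)$, the number of such sequences is at most
\[
  e^{\theta\kappa m^2}\prod_{k\geq1}(1-e^{-\theta k})^{-2}\leq e^{5\sqrt\kappa\,m}.
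\]
Each has at most $2\sqrt\kappa\,m$ nonzero terms. For small $\kappa$, it therefore requires $\xi(x,u(x))=1$ at $m$ or more sites. Thus $\P[Z_m^\circ\geq(1-\kappa)m]\leq(e^{5\sqrt\kappa}p)^m$, which tends to $0$ if $\kappa$ is small.
\end{proof}

For a deterministic function $\varphi$ on $I=\ii{t-m,t+m}$, let $\Straight(\varphi,H)$ be the event that
\begin{enumerate}
\item[(i)] some path on $I$ stays within $H$ of $\varphi$, and
\item[(ii)] no path on $I$ is at least $\varphi+H$ at both ends and at most $\varphi-H-1$ at $t$.
\end{enumerate}
This event depends only on the interior sites of $I$. By \eqref{eq:minimal}, it occurs whenever some least path on $I$ stays within $H$ of $\varphi$.

Let $D$ be a positive integer. We call a scale $m$ \emph{$D$-straight} if for every integer $A\geq1$, there is a function $\varphi$ on an interval of length $2m$ with
\[
  \P[\Straight(\varphi,ADm)]\geq1-C_0A^{-1/2}.
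\]
Here $C_0$ is an absolute constant, large enough for the two proofs in Section~\ref{sec:final}.

\begin{prop}\label{prop:straight}
There is $c=c(p)>0$ such that for large $L$, if all scales $m\leq L$ are $D$-straight, then $D\geq L^c$.
\end{prop}
\begin{proof}
We may assume that $L$ is a scale. Let $m\leq L$ be a scale, let $\varphi$ correspond to $A$, and let $\gamma$ be the $m$-bend of $\varphi$. On $\Straight(\varphi,ADm)$, a fixed triple with bend $\gamma-4AD$ is open, and a fixed triple with bend at most $\gamma+4AD+2$ is not. By \eqref{eq:compare}, $Z_m^\circ$ is within $4AD+5$ of $\gamma$ with probability at least $1-2C_0A^{-1/2}$. For large $A$, this forces $\abs{\gamma-z_m}\leq4AD+5$. Hence
\begin{equation}\label{eq:tight}
  \P\bigl[\abs{Z_m^\circ-z_m}\geq AD\bigr]\leq CA^{-1/2}\qquad\text{for all }A\geq1.
\end{equation}
Next, fix $A$ with $C_0A^{-1/2}\leq\frac1{10}$. The events (i) for the functions $\varphi+3iADm$, $0\leq i<j$, are independent. Each of them opens a fixed triple with bend at least $z_m-CjD$. So
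\begin{equation}\label{eq:lowertail}
  \P[Z_m^\circ\leq z_m-CjD]\leq2^{-j}\qquad\text{for all integers }j\geq1.
\end{equation}

We claim that
\begin{equation}\label{eq:double}
  \abs{z_{2m}-2z_m}\leq CD.
\end{equation}
By \eqref{eq:tight}, every $m$-triple with bend $z_m-CD$ is open with probability at least $\frac9{10}$. Splicing three of them along a parabola shows that $z_{2m}\geq2z_m-CD$, with a larger $C$.

For the other direction, let $z_m+e_iD$, for $i=-1,0,1$, be the $m$-bends at $im$ of the least path defining $Z_{2m}^\circ$. Suppose that $Z_{2m}^\circ\geq2z_m+2k_0D$ for a large power of two $k_0$. By \eqref{eq:tent}, we have $e_0+(e_{-1}+e_1)/2\geq2k_0$. So there is a power of two $k\geq k_0$ with $k\leq\max_ie_i<2k$ and $\min_ie_i\geq-6k$. The values of the path at $-m$, $0$, and $m$ are then within $CkDm$ of deterministic values. Rounding to multiples of $kDm/8$ shows that one of at most $C$ deterministic $m$-triples with bend at least $z_m+kD/2$ is open. By \eqref{eq:tight}, this has probability at most $Ck^{-1/2}$. The sum over $k\geq k_0$ is less than $\frac12$ for large $k_0$, which proves \eqref{eq:double}.

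Now choose $\rho=z_L/L$, which lies in $[0,1-\kappa]$ by Lemma~\ref{lem:kappa}. Summing \eqref{eq:double} over scales gives $\abs{z_m-\rho m}\leq CD$ for all scales $m\leq L$. So \eqref{eq:tight} and \eqref{eq:lowertail} hold with $\rho m$ in place of $z_m$.

Let $m\leq L^{1/20}$ be a scale, and suppose that $\P[Z_m\geq v+3]\geq m^{-16}$. By \eqref{eq:compare} and \eqref{eq:crude}, after centering, every $m$-triple with bend $v$ is $4m^2$-open with probability at least $m^{-16}$. By \eqref{eq:tight}, Lemma~\ref{lem:steer} applies with $n=L$ and with $CD\log^2L$ in place of $D$. It gives $v\leq CD\log^3L$. Therefore $\P[Z_m\geq CD\log^3L]<m^{-16}$ for a suitable $C$. Together with $\abs{Z_m}\leq m$ and \eqref{eq:lowertail}, this shows that
\[
  N(m)\leq CD\log^3L\qquad\text{for all scales }m\leq L^{1/20}.
\]
Proposition~\ref{prop:growth} completes the proof.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:final}

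\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $D$ be the smallest positive integer with $\omega(k)\leq Dk$ for all $k\leq L$. Given a scale $m\leq L/2$, let $u$ be the odometer of the pile with $2m$ sites after $4m^2$ grains have been added, and let $\varphi=\E u$. Then $u$ is a least path on $\ii{0,2m}$. By Markov's inequality, it stays within $ADm$ of $\varphi$ with probability at least $1-2/A$. So $m$ is $D$-straight. Proposition~\ref{prop:straight} gives $D\geq(L/2)^c$, and the theorem follows after decreasing $c$.
\end{proof}

For Theorem~\ref{thm:heights} we have information about one pile only. We recover the smaller scales by a last union bound over signatures.

\begin{proof}[Proof of Theorem~\ref{thm:heights}]
Let $D$ be the smallest positive integer with $\sum_x\E\abs{h_x-\E h_x}\leq DL$. By Proposition~\ref{prop:straight}, it is enough to show that every scale $m\leq\sqrt L$ is $D$-straight. Fix $A$, which we may assume exceeds a large absolute constant, and put $H=ADm$. If $A\geq m$, then $\Straight(0,H)$ always holds. So assume that $A<m$.

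Let $u$ be the odometer after $L^2$ grains have been added, and let $\varphi=\E u$ and $\psi=u-\varphi$. Then $\psi(0)=0$. By \eqref{eq:heights} and Markov's inequality, with probability at least $\frac34$,
\begin{equation}\label{eq:tv}
  \sum_{x=1}^L\abs{\psi(x)-\psi(x-1)}\leq4DL.
\end{equation}
Consider the blocks $I_b=\ii{2bm,2(b+1)m}$ for $0\leq b<B:=\floor{L/2m}$. Note that $B\geq A/4$.

Set $k_0=0$. For $b\geq1$, let $k_b=k_{b-1}$ if $\abs{\psi(2bm)-k_{b-1}H}\leq2H$, and otherwise let $k_b=\floor{\psi(2bm)/H}$. When $k_b\neq k_{b-1}$, the function $\psi$ has moved by at least $\abs{k_b-k_{b-1}}H/3$ since the previous change. So on the event \eqref{eq:tv},
\[
  \sum_b\abs{k_b-k_{b-1}}\leq CB/A.
\]
Call a block bad if the total variation of $\psi$ on it exceeds $H$. On \eqref{eq:tv}, at most $CB/A\leq B/2$ blocks are bad. The signature consisting of the sequence $(k_b)$ and the set of bad blocks therefore takes at most $\exp(CBA^{-1}\log A)$ values.

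On a block $I_b$ that is not bad, $u$ is a least path within $3H$ of $\varphi+k_bH$. So $\Straight(\varphi|_{I_b}+k_bH,3H)$ occurs. For a fixed signature, these events are independent. Their probabilities do not depend on the integer shifts $k_bH$. With $\pi=\max_b\P[\Straight(\varphi|_{I_b},3H)]$, we obtain
\[
  \tfrac34\leq\exp(CBA^{-1}\log A)\,\pi^{B/2}.
\]
Hence $1-\pi\leq CA^{-1}\log A$. Since $\Straight(\varphi,H)$ is increasing in $H$, the scale $m$ is $D$-straight.
\end{proof}

\end{document}
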